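# Repeated distances on the sphere: beyond every power of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u_r(n)$ be the maximum number of unit distances among $n$ points on a sphere of radius $r>1/2$ in $\mathbb R^3$. Apart from the exceptional radius $1/\sqrt2$, the best known lower bound has been $\Omega(n\sqrt{\log n})$, due to Swanepoel and Valtr. We prove that for every algebraic $r>1/2$,
$$u_r(n)\ \ge\ n\exp\Big(\big(\sqrt{8\log 2}-o(1)\big)\sqrt{\log n/\log\log n}\Big).$$
We prove a similar bound for congruent copies of finite spherical patterns with algebraic distances. The construction uses quaternions over a fixed number field.

## 1. Introduction

### Previous results

Leo Moser conjectured that a given distance occurs only $O(n)$ times among $n$ points of a sphere. Erdős, Hickerson and Pach [5] disproved this in 1989. They showed that $u_r(n)=\Omega(n\log^* n)$ for every $r>1/2$, and that $u_{1/\sqrt2}(n)=\Omega(n^{4/3})$. The radius $1/\sqrt2$ is exceptional because unit circles are then great circles, so point–line configurations can be transferred to the sphere. The upper bound $O(n^{4/3})$ holds for all radii [3].

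In 2004 Swanepoel and Valtr [16] proved
$$u_r(n)=\Omega\big(n\sqrt{\log n}\big)\qquad\text{for every } r>1/2 .$$
To our knowledge this has not been improved for any $r\ne1/\sqrt2$; see also the discussion in [1].

The planar problem has recently seen major progress. Erdős's conjectured bound $n^{1+o(1)}$ was disproved [12, 2], the lower bound was raised to $n^{1.014}$ for infinitely many $n$ [14], and the upper exponent $4/3$ was lowered [13]. The planar constructions rely on translations, which the sphere lacks. Even the planar hypercube bound $\Omega(n\log n)$ had no spherical counterpart for $r\neq1/\sqrt2$.

Frankl and Woodruff [6], who note that the problem is far from resolved on spheres of most radii, studied unit paths and cycles on the exceptional sphere. They determined the maximum number $C_k^S(n)$ of unit $k$-cycles up to logarithmic factors, except when $k=3,6,7,9$. For triangles they record $\Omega(n)\le C_3^S(n)\le O(n^{4/3})$.

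### New results

All logarithms are natural.

**Theorem 1.** *For every real algebraic number $r>1/2$, as $n\to\infty$,*
$$u_r(n)\ \ge\ n\exp\left(\big(\sqrt{8\log 2}-o(1)\big)\sqrt{\frac{\log n}{\log\log n}}\right).$$

Thus $u_r(n)/n$ grows faster than every power of $\log n$. The constant $\sqrt{8\log2}=2.35\ldots$ is independent of $r$, though the $o(1)$ term may depend on it. After rescaling to the unit sphere $S^2$, the theorem covers every algebraic distance in $(0,2)$. This includes the distance $1$ and every angular distance in $(0,\pi)$ that is a rational multiple of $\pi$.

For a finite set $X\subset S^2$, let $F_X(n)$ be the maximum number of subsets congruent to $X$ in an $n$-point subset of $S^2$.

**Theorem 2.** *Let $X\subset S^2$ consist of $k\ge3$ points, no two antipodal, whose pairwise distances are algebraic. For all sufficiently large $n$,*
$$F_X(n)\ \ge\ n\exp\left(\frac k4\cdot\frac{(\log n)^{1/k}}{\log\log n}\right).$$

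Taking $X$ to be an orthonormal basis gives a bound for the triangle problem of [6].

**Corollary 3.** *For large $n$, we have $C_3^S(n)\ge n\exp\big(\tfrac34(\log n)^{1/3}/\log\log n\big)$.*

In Section 7 we add a short, independent argument that $C_6^S(n)=\Omega(n^2\log n)$.

Our proof uses algebraicity throughout. It gives no improvement for transcendental radii, and we prove no new upper bounds.

### The idea

This overview is informal and is not used in the proofs. Consider rational points of $S^2$ whose denominators are squarefree products of primes $p\equiv1\pmod 4$. There are roughly $N$ points of denominator $N$, and roughly $M$ rational rotations of denominator $M$. At each prime $p\mid M$, such a rotation has one of $p+1$ local types. For exactly two of these types, $p$ cancels from the denominator of the image of a fixed point.

Rotating a fixed pair of points therefore produces roughly
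$$g\cdot2^{\omega(N_1N_2/g^2)},\qquad g=\gcd(N_1,N_2),$$
pairs with denominators $N_1$ and $N_2$, where $\omega$ counts prime factors. A single denominator gives only about linearly many pairs this way. The gain comes from using many denominators with large common divisors.

The resulting sum is a GCD sum of the kind introduced by Gál [7]. Our optimization is in the spirit of Soundararajan's resonance method [15], which Milićević [11] applied to eigenfunctions on arithmetic surfaces. The description of rotations by quaternions is classical; see [10]. Lemma 6 below is an elementary form of Kneser's idea of neighbouring lattices [9].

## 2. Setting

We treat both theorems together. Let $X=\{x_1,\dots,x_k\}\subset S^2$, where $k\ge2$, the inner products $x_i\cdot x_j$ are algebraic, and $x_i\ne\pm x_j$ for $i\ne j$. For Theorem 1, take $k=2$ and $x_1\cdot x_2=1-1/(2r^2)$, so that $u_r(n)=F_X(n)$.

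Rotate $X$ so that $x_1=(1,0,0)$ and $x_2$ has third coordinate $0$. All coordinates are then algebraic, since they are obtained from the inner products by field operations and square roots. Let $K\subset\mathbb R$ be the number field they generate. Let $d$ be its degree and $\mathcal O$ its ring of integers. Fix a positive integer $b$ with $bx_i\in\mathcal O^3$ for all $i$.

A *prime* means a nonzero prime ideal $\mathfrak p$ of $\mathcal O$. We write $v_{\mathfrak p}$ for its valuation, $\mathbb F_{\mathfrak p}=\mathcal O/\mathfrak p$, and $q_{\mathfrak p}=|\mathbb F_{\mathfrak p}|$. For a scalar or vector $z$ over $K$:

- $v_{\mathfrak p}(z)$ is the minimum valuation of a coordinate of $z$;
- $\|z\|$ is the maximum absolute value of a coordinate of $z$, over all embeddings $K\to\mathbb C$.

### Quaternions

Identify $K^3$ with the pure Hamilton quaternions over $K$. Put
$$R=\mathcal O\oplus\mathcal O\mathbf i\oplus\mathcal O\mathbf j\oplus\mathcal O\mathbf k .$$
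The norm $\nu(\alpha)=\alpha\bar\alpha$ is a sum of four squares. Since $K\subset\mathbb R$, it is nonzero whenever $\alpha\ne0$. Each nonzero $\alpha\in R$ defines a rotation
$$\rho_\alpha(x)=\frac{\alpha x\bar\alpha}{\nu(\alpha)} .$$
We have $\rho_\alpha=\rho_\beta$ if and only if $\beta\in K^\times\alpha$. Pure quaternions satisfy $xx'+x'x=-2\,x\cdot x'$.

Fix a $\mathbb Z$-basis of $R\cong\mathbb Z^{4d}$. There is an integer $A\ge1$ such that, whenever all coordinates of $\alpha\in R$ in this basis have absolute value at most $T$,
$$\|\nu(\alpha)\|\le AT^2,\qquad \|\alpha x_i\bar\alpha\|\le AT^2\quad(1\le i\le k).\tag{1}$$
Set
$$H=A^d,\qquad B=b\cdot H!\,.$$
These constants depend only on $X$.

### Good primes

Call a prime $\mathfrak p$ *good* if

- $q_{\mathfrak p}\equiv1\pmod4$;
- $\mathfrak p\nmid 2B$;
- $v_{\mathfrak p}\big(1-(x_i\cdot x_j)^2\big)=0$ for all $i\ne j$.

The last two conditions exclude only finitely many primes.

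We use Landau's prime ideal theorem: a fixed number field has $(1+o(1))y/\log y$ primes of norm at most $y$. Apply it to $K(\sqrt{-1})$, which is a quadratic extension of $K$. A prime $\mathfrak p\nmid2$ of $K$ splits in this extension exactly when $q_{\mathfrak p}\equiv1\pmod4$, and it then gives two primes of norm $q_{\mathfrak p}$. The other primes of $K$ give only $O(\sqrt y)$ primes of norm at most $y$. Hence
$$\#\{\mathfrak p\text{ good}:q_{\mathfrak p}\le y\}=\Big(\frac12+o(1)\Big)\frac{y}{\log y}.\tag{2}$$

For each good prime, fix $\iota\in\mathbb F_{\mathfrak p}$ with $\iota^2=-1$. The assignment
$$\mathbf i\mapsto\begin{pmatrix}\iota&0\\0&-\iota\end{pmatrix},\qquad \mathbf j\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix}$$
identifies $R/\mathfrak pR$ with the $2\times2$ matrices over $\mathbb F_{\mathfrak p}$. The norm becomes the determinant, and conjugation becomes the adjugate. Every quaternion with $\mathfrak p$-integral coordinates thus acts on $\mathbb F_{\mathfrak p}^2$. In particular each $x_i$ does.

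A *line* in $\mathbb F_{\mathfrak p}^2$ means a one-dimensional subspace. There are $q_{\mathfrak p}+1$ lines.

**Lemma 4.** *At a good prime, each $x_i$ has exactly two eigenlines, and these $2k$ lines are distinct.*

*Proof.* The matrix of $x_i$ has trace $0$ and determinant $1$, so it has the distinct eigenvalues $\pm\iota$. Suppose $x_i$ and $x_j$ share an eigenvector, where $i\ne j$. Applying $x_ix_j+x_jx_i=-2\,x_i\cdot x_j$ to that vector gives $x_i\cdot x_j\equiv\pm1\pmod{\mathfrak p}$. This is impossible at a good prime. ∎

### Points with a prescribed denominator

For a finite set $S$ of good primes, let $P(S)$ be the set of $x\in K^3$ satisfying
$$x\cdot x=1,\qquad\|x\|\le H,\qquad v_{\mathfrak p}(x)=-1\ \ (\mathfrak p\in S),\qquad v_{\mathfrak p}(Bx)\ge0\ \ (\mathfrak p\notin S).$$
The last condition is imposed at all primes outside $S$, good or not. Since $K\subset\mathbb R$, the set $P(S)$ lies on $S^2$.

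## 3. Many rotations

A *datum* $(M,\lambda)$ consists of a finite set $M$ of good primes and a line $\lambda_{\mathfrak p}\subset\mathbb F_{\mathfrak p}^2$ for each $\mathfrak p\in M$. Define
$$D_i(M,\lambda)=\{\mathfrak p\in M:\lambda_{\mathfrak p}\text{ is an eigenline of }x_i\}.$$
By Lemma 4, these $k$ sets are pairwise disjoint.

**Lemma 5.** *There is an injective map $(M,\lambda)\mapsto\rho_{M,\lambda}$ from data to rotations such that*
$$\rho_{M,\lambda}(x_i)\in P\big(M\setminus D_i(M,\lambda)\big)\qquad(1\le i\le k).$$

*Proof.* **Construction.** Put $Q=\prod_{\mathfrak p\in M}q_{\mathfrak p}$ and $T=Q^{1/(2d)}$. Choose a vector $e_{\mathfrak p}$ spanning each $\lambda_{\mathfrak p}$. The additive homomorphism
$$R\to\prod_{\mathfrak p\in M}\mathbb F_{\mathfrak p}^2,\qquad\alpha\mapsto(\alpha e_{\mathfrak p})_{\mathfrak p\in M},$$
has a target of size $Q^2$. The number of elements of $R$ with all coordinates in $\{0,\dots,\lfloor T\rfloor\}$ is $(\lfloor T\rfloor+1)^{4d}>Q^2$, so two of them have the same image. Their difference $\alpha$ is nonzero, satisfies (1), and annihilates $\lambda_{\mathfrak p}$ for every $\mathfrak p\in M$. Fix one such $\alpha$ and set $\rho_{M,\lambda}=\rho_\alpha$.

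**The norm of $\alpha$.** Write $\nu=\nu(\alpha)\ne0$. The matrix of $\alpha$ is singular modulo each $\mathfrak p\in M$. Therefore
$$\nu\mathcal O=\mathfrak a\prod_{\mathfrak p\in M}\mathfrak p$$
for some integral ideal $\mathfrak a$. By (1), every conjugate of $\nu$ has absolute value at most $AQ^{1/d}$. Hence
$$Q\le|\mathrm{Nm}_{K/\mathbb Q}(\nu)|\le A^dQ=HQ.\tag{3}$$

The upper bound in (3) shows that $\mathfrak a$ has norm at most $H$. An ideal contains its norm, so $\mathfrak a$ divides $H!\,\mathcal O$. In particular, no good prime divides $\mathfrak a$. Thus, for good $\mathfrak p$,
$$v_{\mathfrak p}(\nu)=\begin{cases}1,&\mathfrak p\in M,\\0,&\mathfrak p\notin M.\end{cases}\tag{4}$$

The lower bound in (3) shows that every conjugate of $\nu$ has absolute value at least
$$Q/(AQ^{1/d})^{d-1}=A^{1-d}Q^{1/d}.$$
Together with (1), this gives $\|\rho_\alpha(x_i)\|\le A^d=H$.

**Denominators.** If $\mathfrak p\notin M$, then
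$$v_{\mathfrak p}(\rho_\alpha(x_i))\ge-v_{\mathfrak p}(b)-v_{\mathfrak p}(\mathfrak a)\ge-v_{\mathfrak p}(B).$$

Now let $\mathfrak p\in M$. The reduction of $\alpha$ is nonzero, since otherwise $v_{\mathfrak p}(\nu)\ge2$. It therefore has rank one and kernel $\lambda_{\mathfrak p}$. Its adjugate $\bar\alpha$ has image $\lambda_{\mathfrak p}$. Consequently
$$\alpha x_i\bar\alpha\equiv0\pmod{\mathfrak p}\iff x_i\lambda_{\mathfrak p}\subset\lambda_{\mathfrak p}\iff\mathfrak p\in D_i(M,\lambda).$$
By (4), $v_{\mathfrak p}(\rho_\alpha(x_i))$ is nonnegative if $\mathfrak p\in D_i(M,\lambda)$ and equals $-1$ otherwise. This proves that $\rho_\alpha(x_i)\in P(M\setminus D_i(M,\lambda))$.

**Injectivity.** Suppose that data $(M,\lambda)$ and $(M',\lambda')$, with chosen quaternions $\alpha$ and $\alpha'$, give the same rotation. Then $\alpha'=z\alpha$ for some $z\in K^\times$, and $\nu(\alpha')=z^2\nu(\alpha)$. At each good prime, the valuations of the two norms have the same parity and lie in $\{0,1\}$, so they are equal. By (4), $M=M'$. Moreover $z$ is a unit at every $\mathfrak p\in M$, so $\alpha$ and $\alpha'$ have the same kernel modulo $\mathfrak p$. Hence $\lambda=\lambda'$. ∎

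## 4. Few points

Put $w(S)=\prod_{\mathfrak p\in S}(q_{\mathfrak p}+1)$.

**Lemma 6.** *There is a constant $C_0$, depending only on $X$, such that $|P(S)|\le C_0\,w(S)$ for every finite set $S$ of good primes.*

*Proof.* For each $\mathfrak p\in S$, fix $\pi_{\mathfrak p}\in K$ with $v_{\mathfrak p}(\pi_{\mathfrak p})=1$. If $x\in P(S)$, the vector $\pi_{\mathfrak p}x$ is $\mathfrak p$-integral and nonzero modulo $\mathfrak p$. Its inner product with itself is $\pi_{\mathfrak p}^2$. Its reduction therefore defines a point of the smooth projective conic
$$\xi_1^2+\xi_2^2+\xi_3^2=0$$
over $\mathbb F_{\mathfrak p}$. This conic has $q_{\mathfrak p}+1$ points. Call the resulting tuple of conic points, indexed by $S$, the *type* of $x$. There are at most $w(S)$ types, so it suffices to bound the number of points of each type.

Let $x\ne x'$ have the same type, and let $\mathfrak p\in S$. There is a $\mathfrak p$-unit $u$ with $\pi_{\mathfrak p}x'\equiv u\pi_{\mathfrak p}x\pmod{\mathfrak p}$. Thus $\eta=x'-ux$ is $\mathfrak p$-integral. Since
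$$\eta\cdot\eta=1+u^2-2u\,(x\cdot x')$$
and $2u$ is a $\mathfrak p$-unit, $x\cdot x'$ is $\mathfrak p$-integral.

At primes outside $S$, both $Bx$ and $Bx'$ are integral. It follows that
$$z=B^2(2-2\,x\cdot x')=B^2\,(x-x')\cdot(x-x')$$
belongs to $\mathcal O$. It is positive, because $x$ and $x'$ are distinct real vectors. Also $\|z\|\le12B^2H^2$. The norm of $z$ is a nonzero integer, so
$$z\ge(12B^2H^2)^{1-d}.$$
Distinct points of the same type are therefore separated by a Euclidean distance bounded below in terms of $X$ alone. Only boundedly many such points fit on $S^2$. ∎

## 5. Combining many denominators

Write $(a)_t=a(a-1)\cdots(a-t+1)$, and define
$$G(m,s,t,y)=\frac{2^{kt}\,(m-s)_t\,(s)_{(k-1)t}}{(t!)^k\,y^{(k-1)t}} .$$

**Proposition 7.** *Let $n$ be an integer with $\ell:=\log n\ge4k$. Let $\mathcal B_j$ be finitely many pairwise disjoint sets of good primes, with $|\mathcal B_j|=m_j$ and*
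$$\ell<q_{\mathfrak p}+1\le y_j\qquad(\mathfrak p\in\mathcal B_j).$$
*Let $s_j,t_j$ be positive integers with $(k-1)t_j\le s_j$ and $s_j+t_j\le m_j$. Suppose that*
$$\sum_js_j\le\ell,\qquad C_0\prod_j\binom{m_j}{s_j}y_j^{s_j}\le n.\tag{5}$$
*Then, for a constant $c_0>0$ depending only on $X$,*
$$F_X(n)\ge c_0\,n\prod_jG(m_j,s_j,t_j,y_j).$$

*Proof.* Let $\mathcal S$ be the family of sets $S\subset\bigcup_j\mathcal B_j$ with $|S\cap\mathcal B_j|=s_j$ for all $j$. Put
$$P=\bigcup_{S\in\mathcal S}P(S),\qquad W=\sum_{S\in\mathcal S}w(S).$$
Lemma 6 and (5) give $|P|\le C_0W\le n$.

We construct data in four steps.

1. Choose $S\in\mathcal S$.
2. Choose a set $D_1$ disjoint from $S$, consisting of $t_j$ primes from each $\mathcal B_j$. Put $M=S\cup D_1$.
3. Choose pairwise disjoint subsets $D_2,\dots,D_k$ of $S$, each consisting of $t_j$ primes from each $\mathcal B_j$.
4. For $\mathfrak p\in D_i$, let $\lambda_{\mathfrak p}$ be either eigenline of $x_i$. For every other $\mathfrak p\in M$, let $\lambda_{\mathfrak p}$ be any of the $q_{\mathfrak p}+1-2k$ lines that are not eigenlines of any $x_i$.

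By Lemma 4, $D_i(M,\lambda)=D_i$ for every $i$. The datum thus determines all the $D_i$, and also $S=M\setminus D_1$. So different choices give different data. Each set $M\setminus D_i$ belongs to $\mathcal S$. By Lemma 5, different choices therefore give different rotations $\rho$ with $\rho X\subset P$.

For a fixed $S$, the number of choices in steps 2 and 3 is
$$\prod_j\frac{(m_j-s_j)_{t_j}\,(s_j)_{(k-1)t_j}}{(t_j!)^k}.$$
The number of choices in step 4 is
$$2^{k\sum_jt_j}\prod_{\mathfrak p\in S\setminus(D_2\cup\dots\cup D_k)}(q_{\mathfrak p}+1-2k)\ \ge\ \Big(1-\frac{2k}{\ell}\Big)^{|S|}\,w(S)\prod_j\frac{2^{kt_j}}{y_j^{(k-1)t_j}} .$$
Since $|S|\le\ell$ and $2k/\ell\le1/2$, we have $(1-2k/\ell)^{|S|}\ge e^{-4k}$. Summing over $S$, we obtain at least
$$e^{-4k}\,W\prod_jG(m_j,s_j,t_j,y_j)$$
rotations taking $X$ into $P$. In particular, $P$ is nonempty.

A rotation is determined by the images of the independent vectors $x_1,x_2$. Each copy of $X$ therefore arises from at most $k^2$ rotations.

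Finally, take $\lfloor n/|P|\rfloor\ge n/(2C_0W)$ pairwise disjoint rotated copies of $P$; generic rotations suffice. Add arbitrary points to make the total exactly $n$. This proves the proposition with $c_0=e^{-4k}/(2k^2C_0)$. ∎

We always choose $t$ as in the next lemma.

**Lemma 8.** *Let*
$$t=\left\lfloor2\left(\frac{(m-s)\,s^{k-1}}{y^{k-1}}\right)^{1/k}\right\rfloor.\tag{6}$$
*If $t\to\infty$, $t=o(s)$ and $t=o(m-s)$, then $\log G(m,s,t,y)\ge(k-o(1))\,t$.*

*Proof.* By the hypotheses and Stirling's formula,
$$G(m,s,t,y)^{1/t}=(1+o(1))\,\frac{e^k\,2^k(m-s)s^{k-1}}{t^k\,y^{k-1}} .$$
By (6), this is at least $(1-o(1))e^k$. ∎

## 6. Proofs of the theorems

Throughout this section, $\ell=\log n$ and $L=\log\log n$.

### Proof of Theorem 2

Use a single block, consisting of the good primes with $\ell<q_{\mathfrak p}+1\le y:=2\ell$. By (2), its size is $m=(1+o(1))\ell/(2L)$. Take $s=\lfloor m/2\rfloor$. Then
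$$\log\left(\binom msy^s\right)\le m\log2+s\log y=\big(\tfrac14+o(1)\big)\ell,$$
so (5) holds for large $n$. Formula (6) gives
$$t=(1+o(1))\,\frac{m}{y^{1-1/k}}=(1+o(1))\,\frac{(2\ell)^{1/k}}{4L}.$$
Thus $t\to\infty$, $t=o(s)$ and $t=o(m-s)$. Proposition 7 and Lemma 8 yield
$$\log\frac{F_X(n)}n\ge\big(2^{1/k}-o(1)\big)\,\frac k4\cdot\frac{\ell^{1/k}}L .$$
Since $2^{1/k}>1$, the theorem follows. ∎

### Proof of Theorem 1

Now $k=2$. We gain an extra factor of order $\sqrt L$ in the exponent by using primes of many different sizes.

Fix $0<\varepsilon<1/2$. All estimates below are for $n\to\infty$ with $\varepsilon$ fixed, and they are uniform in the block index $j$. Put
$$h=\frac{\log(1+\varepsilon)}L,\qquad\kappa_\varepsilon=\frac{\varepsilon}{(1+\varepsilon)\log(1+\varepsilon)},\qquad I_\varepsilon=\int_{1+\varepsilon}^{1/\varepsilon}\frac{du}{u(2u-1)} .$$

**The blocks.** For every integer $j$ such that $u_j:=jh$ lies in $[1+\varepsilon,1/\varepsilon]$, set
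$$y_j=\ell^{u_j}=(1+\varepsilon)^j,\qquad\mathcal B_j=\Big\{\mathfrak p\text{ good}:\frac{y_j}{1+\varepsilon}<q_{\mathfrak p}+1\le y_j\Big\}.$$
These blocks are disjoint. For large $n$, all their primes satisfy $q_{\mathfrak p}+1>\ell$. By (2), their sizes $m_j$ satisfy
$$\frac{m_j}{y_j}=(1+o(1))\,\frac{\varepsilon}{1+\varepsilon}\cdot\frac1{2u_jL}=(1+o(1))\,\frac{\kappa_\varepsilon h}{2u_j}.\tag{7}$$
Since $h\to0$, convergence of Riemann sums gives
$$\sum_j\frac h{u_j(2u_j-1)}=I_\varepsilon+o(1).\tag{8}$$

**The number of points.** Choose
$$s_j=\left\lfloor\frac{(1-\varepsilon)\,\ell}{I_\varepsilon L}\cdot\frac h{u_j(2u_j-1)^2}\right\rfloor.\tag{9}$$
Then $s_j=\Theta(\ell/L^2)$, so $\log s_j=(1+o(1))L$. There are $O(L)$ blocks, so $\sum_js_j=O(\ell/L)$.

By (7), we have $\ell^{1+\varepsilon-o(1)}\le m_j\le y_j$ for large $n$. In particular, $s_j=o(m_j)$. Using $\binom ms\le(em/s)^s$, and then (9) and (8), we get
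$$\log\prod_j\binom{m_j}{s_j}y_j^{s_j}\le\sum_js_j\log\frac{e\,y_j^2}{s_j}=\sum_js_j\big(2u_j-1+o(1)\big)L=(1-\varepsilon+o(1))\,\ell .$$
Hence (5) holds for large $n$.

**The number of pairs.** Define $t_j$ by (6). By (7) and (9),
$$t_j=(2+o(1))\sqrt{\frac{s_jm_j}{y_j}}=(1+o(1))\sqrt{\frac{2(1-\varepsilon)\kappa_\varepsilon\,\ell}{I_\varepsilon L}}\cdot\frac h{u_j(2u_j-1)} .$$
Thus $t_j=\Theta(\ell^{1/2}L^{-3/2})$. This tends to infinity, and it is both $o(s_j)$ and $o(m_j-s_j)$. Proposition 7, Lemma 8 and (8) now give
$$\log\frac{u_r(n)}n\ \ge\ \log c_0+(2-o(1))\sum_jt_j=\Big(\sqrt{8(1-\varepsilon)\kappa_\varepsilon I_\varepsilon}-o(1)\Big)\sqrt{\frac\ell L}.$$

As $\varepsilon\to0$, we have $\kappa_\varepsilon\to1$ and
$$I_\varepsilon\to\int_1^\infty\frac{du}{u(2u-1)}=\Big[\log\frac{2u-1}u\Big]_1^\infty=\log2 .$$
Therefore
$$\liminf_{n\to\infty}\frac{\log(u_r(n)/n)}{\sqrt{\log n/\log\log n}}\ge\sqrt{8\log2},$$
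which is Theorem 1. ∎

## 7. Six-cycles on the exceptional sphere

Frankl and Woodruff [6, Proposition 2] record the lower bound $C_6^S(n)=\Omega(n^2\log\log n)$, which they derive from a construction of Klavík, Král' and Mach [8]. Counting triangles in Elekes's standard point–line grid [4] gives more.

**Proposition 9.** *There are $n$ points and $n$ lines in the plane whose incidence graph contains $\Omega(n^2\log n)$ six-cycles. Moreover, $C_6^S(n)=\Omega(n^2\log n)$.*

*Proof.* Take the integer points of $[1,3N]\times[1,3N^2]$. Take the lines $y=\sigma x+\tau$ with integers $|\sigma|\le2N$ and $|\tau|\le9N^2$. There are $O(N^3)$ points and lines.

Choose integers $x,\sigma,a,b,u,v\in[1,N]$ and $y\in[1,N^2]$ with $au=bv$. The three points
$$(x,y),\qquad\big(x+a,\ y+(\sigma+u)a\big),\qquad\big(x+a+b,\ y+\sigma(a+b)\big)$$
belong to the grid. The lines joining them have the distinct slopes $\sigma+u$, $\sigma-v$ and $\sigma$, and all three belong to our family. Different choices give different triangles.

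To count solutions of $au=bv$, take $(a,b,u,v)=(ge,gf,hf,he)$, where $e,f\le N$ are coprime positive integers and $1\le g,h\le N/\max(e,f)$. These solutions are distinct, and their number is
$$\sum_{\substack{e,f\le N\\ \gcd(e,f)=1}}\left\lfloor\frac N{\max(e,f)}\right\rfloor^2=\Omega(N^2\log N).$$
There are thus $\Omega(N^6\log N)$ triangles. Taking $N=\lfloor cn^{1/3}\rfloor$ for a small constant $c>0$ proves the first assertion.

For the second, map each point $(x,y)$ to the vector of length $1/\sqrt2$ in direction $(x,y,1)$. Map each line $y=\sigma x+\tau$ to the vector of length $1/\sqrt2$ in direction $(\sigma,-1,\tau)$. Both maps are injective. Their images are disjoint, because the second coordinates have opposite signs. Incident pairs become orthogonal vectors, which are at distance $1$. ∎

## References

1. P. Ágoston and D. Pálvölgyi, *An improved constant factor for the unit distance problem*, arXiv:2006.06285.
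2. N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, *Remarks on the disproof of the unit distance conjecture*, arXiv:2605.20695.
3. K. Clarkson, H. Edelsbrunner, L. Guibas, M. Sharir and E. Welzl, *Combinatorial complexity bounds for arrangements of curves and spheres*, Discrete Comput. Geom. 5 (1990), 99–160.
4. G. Elekes, *Sums versus products in number theory, algebra and Erdős geometry*, in Paul Erdős and His Mathematics II, Bolyai Soc. Math. Stud. 11 (2002), 241–290.
5. P. Erdős, D. Hickerson and J. Pach, *A problem of Leo Moser about repeated distances on the sphere*, Amer. Math. Monthly 96 (1989), 569–575.
6. N. Frankl and D. Woodruff, *On some non-rigid unit distance patterns*, arXiv:2202.02919.
7. I. S. Gál, *A theorem concerning Diophantine approximations*, Nieuw Arch. Wiskunde 23 (1949), 13–38.
8. P. Klavík, D. Král' and L. Mach, *Triangles in arrangements of points and lines in the plane*, J. Combin. Theory Ser. A 118 (2011), 1140–1142.
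9. M. Kneser, *Klassenzahlen definiter quadratischer Formen*, Arch. Math. 8 (1957), 241–250.
10. A. Lubotzky, R. Phillips and P. Sarnak, *Hecke operators and distributing points on the sphere I*, Comm. Pure Appl. Math. 39 (1986), S149–S186.
11. D. Milićević, *Large values of eigenfunctions on arithmetic hyperbolic surfaces*, Duke Math. J. 155 (2010), 365–401.
12. OpenAI, *Planar point sets with many unit distances*, manuscript, 2026.
13. OpenAI, *A power saving for planar unit distances*, preprint, September 2026, github.com/openai/math.
14. W. Sawin, *An explicit lower bound for the unit distance problem*, arXiv:2605.20579.
15. K. Soundararajan, *Extreme values of zeta and L-functions*, Math. Ann. 342 (2008), 467–486.
16. K. J. Swanepoel and P. Valtr, *The unit distance problem on spheres*, in Towards a Theory of Geometric Graphs (J. Pach, ed.), Contemp. Math. 342, Amer. Math. Soc., 2004.
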